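\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\pfstep}[1]{\smallskip\noindent{\it #1.}}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\rd}{\partial}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\bL}{\mathbf L}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}
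\newcommand{\app}{\mathrm{app}}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title[Instability under an external Kepler potential]{Instability of spherical steady states\\ of the gravitational Vlasov--Poisson system\\ under an external Kepler potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a self-gravitating collisionless gas around a fixed point mass, the known nonlinear phase mixing and linear damping theorems assume spherical symmetry and a positive lower bound on the angular momentum. We show that the steady states in this class are unstable once the symmetry is dropped.

First, for every such steady state, of any mass and under a mild condition on circular orbits, the linearized field can grow linearly in time, and a generic nonlinear perturbation of size $\delta$ produces a field of size $\delta^{3/4}$. Second, we construct smooth steady states of any small size $\ep$ which are nonlinearly unstable in the sense of Lyapunov: arbitrarily small smooth perturbations grow at a rate comparable to $\ep$, until the non-spherical part of the field of the gas is comparable to the whole of it. Third, an open and dense set of smooth steady states in the class is nonlinearly unstable. Hence there is no uniform rate of relaxation near the zero solution or near any smooth steady state in the class.
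\end{abstract}

\maketitle

\section{Introduction}

We study a density $f(t,x,v)\geq 0$, with $x\in\R^3\setminus\{0\}$ and $v\in\R^3$, which solves
\begin{equation}\label{eq:VP}
\begin{gathered}
\rd_t f+v\cdot\nabla_x f-\nabla_x(\Phi+\varphi)\cdot\nabla_v f=0,\qquad \Phi(x)=-\frac1{|x|},\\
\varphi=\Delta^{-1}\rho[f],\qquad \rho[f]=\int_{\R^3}f\ud v .
\end{gathered}
\end{equation}
Throughout, $r=|x|$, $\hat x=x/r$, $w=v\cdot\hat x$, $\bL=x\times v$ and $L=|\bL|^2$.

Gas on bounded orbits does not disperse, and \eqref{eq:VP} has arbitrarily small steady states. Chaturvedi and Luk \cite{CL} asked for the long-time asymptotics of small solutions, and suggested that they may settle down to steady states by phase mixing. For spherically symmetric data of size $\ep$, supported on bounded non-circular orbits with $L$ bounded below, they proved decay of $\rd_t\varphi$ up to time $\ep^{-1}(\log\frac1\ep)^{-2}$. Had\v zi\'c and Schrecker \cite{HS} proved linear damping around nontrivial small steady states, again in spherical symmetry and with $L$ bounded below. Chaturvedi and Luk also showed that the Kepler flow itself mixes without any symmetry. This leads to the following question.

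\begin{question}\label{q}
Are the steady states of the spherically symmetric theory stable under general perturbations? Does their gravitational field relax at a rate controlled by a norm of the data?
\end{question}

We give negative answers. The steady states in question are the following.

\begin{definition}\label{def:shell}
A \textbf{shell} is a nonzero stationary solution $0\leq f_*\in C^1_c(\{L>0\})$ of \eqref{eq:VP} such that $f_*(Ax,Av)=f_*(x,v)$ for all $A\in SO(3)$. We write $\rho_*$ and $\varphi_*$ for its density and potential. A shell is \textbf{nondegenerate} if $\rho_*>0$ at the radius of each circular orbit contained in $\supp f_*$.
\end{definition}

No smallness is assumed. Shells in the class of \cite{CL} contain no circular orbits, so they are nondegenerate. So are the polytropic shells of \cite{HS}; see Remark~\ref{rmk:poly}.

Our first result holds for all nondegenerate shells. It involves Hamilton's vector
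\begin{equation}\label{eq:h}
\bh(x,v)=v-\frac{\bL\times\hat x}{L},
\end{equation}
which is conserved by the Kepler flow.

\begin{theorem}[Every nondegenerate shell drifts]\label{thm:drift}
Let $f_*$ be a nondegenerate shell.
\begin{enumerate}
\item (Linear growth) For each $d\in\R^3$, the linearization of \eqref{eq:VP} at $f_*$ has a continuous, compactly supported solution $g_1+tg_0$ whose potential is $t\,d\cdot\nabla\varphi_*$.
\item (Nonlinear amplification) There are a neighborhood $\mathcal N$ of $\supp f_*$ and a constant $c>0$ with the following property. Suppose that $0\leq f_\ini\in C^1_c(\mathcal N)$ satisfies
\[
p:=\Big|\iint \bh f_\ini\ud x\ud v\Big|>0,\qquad \|f_\ini-f_*\|_{L^1}\leq c\,p^{1/2}.
\]
Then the solution of \eqref{eq:VP} with data $f_\ini$ exists up to some time $t\leq 2p^{-1/4}$ at which
\[
\|\nabla\varphi(t)-\nabla\varphi_*\|_{L^\infty}\geq c\,p^{3/4}.
\]
\end{enumerate}
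\end{theorem}

Part (2) applies, for all small $\delta$, to any nonnegative family $f_*+\delta g$ supported in $\mathcal N$ with $\iint\bh g\neq0$. The field perturbation then reaches size $\delta^{3/4}$. An example is $f_\ini=(1+\delta\, d\cdot\bh)f_*$ with $d\neq0$, whose initial field is exactly that of $f_*$.

The next two results concern instability in the sense of Lyapunov.

\begin{definition}\label{def:unstable}
A smooth shell $f_*$ is \textbf{exponentially unstable}, with rate $\sigma>0$ and amplitude $a>0$, if the following holds. For every $\delta\in(0,1]$ there is a smooth solution $f^\delta\geq0$ of \eqref{eq:VP} on $[0,T_\delta]$, where $T_\delta=\sigma^{-1}\log\frac1\delta$, such that
\begin{align}
\|f^\delta(0)-f_*\|_{C^k}&\leq C_k\delta\quad\text{for every }k,\label{eq:un1}\\
\|\nabla\varphi^\delta(t)-\nabla\varphi_*\|_{L^2}&\leq 3a\delta e^{\sigma t}\quad\text{for }0\leq t\leq T_\delta,\label{eq:un2}\\
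\|\nabla\varphi^\delta(T_\delta)-\nabla\varphi_*\|_{L^2}&\geq a.\label{eq:un3}
\end{align}
The solutions are supported in a compact subset of $\{L>0\}$. This set and the constants $C_k$ are independent of $\delta$.
\end{definition}

Our main theorem says that smallness gives no protection.

\begin{theorem}[Symmetry breaking for small shells]\label{thm:main}
Let $L_0>0$ and $-\frac1{2L_0}<H_0<0$. There is a neighborhood $\mathcal O$ of $(H_0,L_0)$ such that, for every nonzero $0\leq F\in C^\infty_c(\mathcal O)$, there exist $\ep_0,c>0$ for which the following holds whenever $0<\ep\leq\ep_0$.
\begin{enumerate}
\item (Existence) There is a smooth shell $f_*=\ep F(\frac12|v|^2+\Phi+\varphi_*,L)$ with $\|f_*\|_{C^k}\ls_k\ep$ for all $k$.
\item (Nonlinear instability) This shell is exponentially unstable, with rate $\sigma$ and amplitude $a$ in $[c\ep,c^{-1}\ep]$.
\item (Loss of spherical symmetry) The solutions in Definition~\ref{def:unstable} can be chosen so that $\|\nabla\varphi^\delta(T_\delta)-\nabla\psi\|_{L^2}\geq a$ for every radial function $\psi$.
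\end{enumerate}
\end{theorem}

We say that smooth shells converge if they converge in every $C^k$ and their supports stay in a fixed compact subset of $\{L>0\}$.

\begin{theorem}[Generic instability]\label{thm:generic}
There is a set $\mathcal G$ of exponentially unstable smooth shells which is open and dense. That is, every smooth shell is a limit of elements of $\mathcal G$, and every sequence of smooth shells converging to an element of $\mathcal G$ eventually lies in $\mathcal G$.
\end{theorem}

\begin{corollary}[No uniform rate of relaxation]\label{cor}
Let $f_*$ be zero or a smooth shell, and let $k\in\mathbb N$ and $\gamma>0$. There is $b>0$ such that, for every $T$, some smooth nonnegative solution with $\|f(0)-f_*\|_{C^k}\leq\gamma$ satisfies
\[
\|\nabla\varphi(t_2)-\nabla\varphi(t_1)\|_{L^2}\geq b\qquad\text{for some }t_2>t_1>T.
\]
If $f_*=0$ and $\gamma\leq1$, one can take $b\gtrsim_k\gamma$.
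\end{corollary}

\begin{remark}[Comparison with the symmetric theory]
The orbit $(H_0,L_0)$ in Theorem~\ref{thm:main} is arbitrary, and the proof allows the solutions to be supported in any prescribed neighborhood of $\supp f_*$, at the cost of changing $c$. The unstable solutions can therefore be placed in the support class of \cite{CL}. They remain almost stationary for as long as we wish, and then their field changes by an amount comparable to its initial size.
\end{remark}

\begin{remark}[Polytropic shells]\label{rmk:poly}
The steady states of \cite{HS} have the form $\ep(E_0-H)_+^\mu(L-L_0)_+^\nu$, where $H$ is the particle energy, $L_0>0$, $\mu>2$ and $\nu>1$. They are $C^1$. Their density is positive exactly where $\Phi+\varphi_*+\frac{L_0}{2r^2}<E_0$, and this holds on every circular orbit in the support. Thus the steady states that are linearly damped in spherical symmetry all have linearly growing non-radial perturbations.
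\end{remark}

\begin{remark}[What is not proved]
We do not decide whether each individual small solution converges as $t\to\infty$. Corollary~\ref{cor} excludes only uniform convergence. We also do not claim that every shell is unstable in the sense of Lyapunov, or that the exponent $3/4$ is optimal. Density in Theorem~\ref{thm:generic} is obtained by adding a faint outer shell, so the rate and amplitude are not uniform on $\mathcal G$.
\end{remark}

\subsection{Ideas of proof}

\subsubsection{An almost conserved momentum}
The fixed point mass destroys the conservation of $\iint vf$. We show that $\iint\bh f$ takes its place near a shell. Its time derivative is exactly
\[
\iint f\,\frac rL\,(\bn\otimes\bn-\tau\otimes\tau)\nabla\varphi\ud x\ud v,
\]
where $\bn$ and $\tau$ are the unit vectors along $\bL$ and along the tangential velocity. The matrix averages to zero against a spherically symmetric density. Hence this expression is quadratic in the perturbation. The lower bound on $L$ is essential here, because $\bh$ is singular at $L=0$.

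\subsubsection{The drift}
The mass of the shell makes every orbit in its support precess backwards. This allows us to write $\bh$ as a time derivative along the stationary flow, twice over. We obtain a moment of $f$ which behaves like the second time integral of the almost conserved momentum. It must grow quadratically in time, which is impossible if the field stays too small. The argument needs no information on the spectrum of the linearized operator.

\subsubsection{Negative inertia}
Growing modes $e^{\lambda t}$ with $\lambda>0$ are detected by a quadratic form $Q_\lambda$. On the drift mode, $Q_\lambda=\fm\lambda^2+O(\lambda^3)$, where $\fm$ is an effective inertia. We compute the limit of $\fm$ for small shells. It is bounded above by $C-c\|\rho_*\|_{L^2}^2/\|\rho_*\|_{L^1}^2$. The density of a single Kepler orbit, averaged over rotations, has inverse square root singularities at the turning points and just fails to be in $L^2$. So $\fm<0$ for shells concentrated near one orbit.

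\subsubsection{Uniformity in the size of the shell}
For small shells the growth rate is of order $\ep$, while the orbital frequencies are of order one. Differentiating the resolvent of the transport operator could therefore cost powers of $\ep^{-1}$. It does not, because after one radial period the flow is a rotation by an angle $2\pi+O(\ep)$. This gives estimates without loss in every Sobolev space, and lets us follow the growing mode until it has size comparable to $\ep$.

\subsection{Related works}

\subsubsection{Results in spherical symmetry}
Schulze \cite{Schulze} constructed shells around a fixed point mass and proved their stability under spherically symmetric perturbations. Linear damping and oscillation were studied in \cite{HRSS,HS}. Eo \cite{Eo} extended the nonlinear theorem of \cite{CL} to the Einstein--Vlasov system near Schwarzschild. Kepka and Widmayer \cite{KW} treated radial data on hyperbolic orbits. The obstruction found here differs from the plasma echoes of \cite{MV,Bed}, since it is already present in the linearization at a steady state.

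\subsubsection{The loss cone in stellar dynamics}
The closest earlier work is in the astrophysics literature, where the absence of low angular momenta is called an empty loss cone. Using orbit averaging, Tremaine \cite{Tremaine} found that spherical systems with an empty loss cone have a neutral lopsided mode, corresponding to a displacement relative to the central mass. Polyachenko, Polyachenko and Shukhman \cite{PPS2} studied this zero-frequency mode further. In \cite{PPS1,PPS2} they also found instabilities of the averaged linear equations for distributions localized in angular momentum. The stationary mode $g_0$ of Theorem~\ref{thm:drift} is this neutral mode, and we claim no novelty for it. To our knowledge, the linear growth, the nonlinear use of $\bh$, the criterion $\fm<0$ and the nonlinear instability theorems for \eqref{eq:VP} are new.

\subsubsection{Stability and instability of galaxies}
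Without a point mass, decreasing functions of the energy are orbitally stable modulo translations; see \cite{LMR}. The search for growing modes through a self-adjoint family depending on $\lambda$ follows Guo and Lin \cite{GL}; see also \cite{WGLZ}. The passage from a growing mode to nonlinear instability uses Grenier's method of high order approximate solutions \cite{Grenier}.

\subsection{Outline of the paper}
\textbf{Section~\ref{sec:setup}} describes the characteristics of a shell, and \textbf{Section~\ref{sec:drift}} proves Theorem~\ref{thm:drift}. The remaining sections prove Theorems~\ref{thm:main} and \ref{thm:generic}. We introduce $Q_\lambda$ in \textbf{Section~\ref{sec:form}}, and show in \textbf{Section~\ref{sec:nonlinear}} that a negative direction of $Q_\lambda$ implies nonlinear instability. In \textbf{Section~\ref{sec:small}} we compute the inertia of small shells, and in \textbf{Section~\ref{sec:end}} we conclude.

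\section{Notations and the characteristics of a shell}\label{sec:setup}

Fix a shell $f_*$. Set $V=\Phi+\varphi_*$ and $H=\frac12|v|^2+V$, and write
\[
\{a,b\}=\nabla_xa\cdot\nabla_vb-\nabla_va\cdot\nabla_xb,\qquad \T a=\{a,H\}=v\cdot\nabla_xa-\nabla V\cdot\nabla_va .
\]
Let $Z_s$ be the flow of $\T$, and let $\langle a,b\rangle=\iint ab\ud x\ud v$. We use $\langle a,\{b,c\}\rangle=\langle c,\{a,b\}\rangle$ when one of the functions has compact support. Since $Z_s$ is symplectic and preserves $f_*$, we have
\begin{equation}\label{eq:commute}
\T\{a,f_*\}=\{\T a,f_*\}
\end{equation}
in the sense of distributions whenever $a$ and $\T a$ are $C^1$. With $\psi=\varphi-\varphi_*$, the system \eqref{eq:VP} and its linearization read
\begin{gather}
\rd_tf+\T f=\nabla\psi\cdot\nabla_vf,\qquad \Delta\psi=\rho[f-f_*],\label{eq:NL}\\
\rd_tg+\T g=\{\psi,f_*\},\qquad \Delta\psi=\rho[g].\label{eq:lin}
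\end{gather}

On $\{L>0\}$ we put $\ell=\sqrt L$, $\bn=\bL/\ell$ and $\tau=\bn\times\hat x$. We let $\Rot(\alpha)$ be the rotation by the angle $\alpha$ about $\bn$. It acts on vectors, and on a point $z=(x,v)$ by rotating both $x$ and $v$.

The potential $V$ is $C^3$ for $r>0$, and $(r^2V')'=r^2\rho_*\geq0$. Hence $r^3V'$ has positive derivative and increases from $0$ to $\infty$. It follows that $W_L=V+\frac L{2r^2}$ has exactly one critical point $r_L$, a nondegenerate minimum. The bounded orbits with $L>0$ thus fill the set $\mathcal U=\{L>0,\ H<0\}$, which contains $\supp f_*$. Each level set of $(H,L)$ in $\mathcal U$ is obtained by rotating a single orbit. So $f_*$ is constant on these level sets, and in particular it is even in $v$.

\begin{lemma}\label{lem:period}
There are positive $C^1$ functions $P$ and $\Theta$ on $\mathcal U$, invariant under $Z_s$ and under rotations, such that
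\begin{equation}\label{eq:return}
Z_{P(z)}(z)=\Rot(\Theta(z))z .
\end{equation}
They are smooth if $f_*$ is smooth. If $f_*$ is nondegenerate, then $\Theta<2\pi$ on $\supp f_*$.
\end{lemma}

\begin{proof}
\pfstep{Step 1: Regularity} Write $W_L(r)-W_L(r_L)=\frac12\xi^2$, where
\[
\xi=(r-r_L)q,\qquad q=\Big(2\int_0^1(1-s)W_L''(r_L+s(r-r_L))\ud s\Big)^{1/2}.
\]
Then $r\mapsto\xi$ is a diffeomorphism onto its image. The function
\[
\kappa=\frac{\rd r}{\rd\xi}=q\Big/\int_0^1W_L''(r_L+s(r-r_L))\ud s
\]
is positive and $C^1$ in $(\xi,L)$. The radial motion is $\dot\xi=w/\kappa$, $\dot w=-\xi/\kappa$, and the polar angle $\vartheta$ in the orbital plane obeys $\dot\vartheta=\ell/r^2$. Therefore \eqref{eq:return} holds with
\begin{equation}\label{eq:PTheta}
P=\int_0^{2\pi}\kappa(\xi\cos\alpha+w\sin\alpha,L)\ud\alpha,\qquad
\Theta=\ell\int_0^{2\pi}\frac{\kappa}{r^2}(\xi\cos\alpha+w\sin\alpha,L)\ud\alpha .
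\end{equation}
These formulas give the stated regularity, including at circular orbits.

\pfstep{Step 2: Precession} On a non-circular orbit, $u=1/r$ satisfies $u''+u=r^2V'/L$ as a function of $\vartheta$. Hence $y=u'$ solves
\begin{equation}\label{eq:Sturm}
y''+\Big(1+\frac{r^4\rho_*}L\Big)y=0 .
\end{equation}
If $\vartheta=0$ at the pericenter, then $0$ and $\Theta/2$ are consecutive zeros of $y$. If the orbit lies in $\supp f_*$, then $\rho_*$ is not identically zero between its turning points. Sturm's comparison theorem gives $\Theta/2<\pi$. On a circular orbit, $W_L''=\rho_*+L/r^4$, so $\Theta=2\pi(1+r^4\rho_*/L)^{-1/2}$. This is less than $2\pi$ when $\rho_*>0$.
\end{proof}

For $\eta>0$, let $\K_\eta$ be the set of points at which $(H,L)$ is within distance $\eta$ of its range on $\supp f_*$. For small $\eta$, this is a compact invariant subset of $\mathcal U$, and it shrinks to $\supp f_*$ as $\eta\to0$.

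\begin{lemma}\label{lem:persist}
Let $\K_{2\eta}\subseteq\K$, where $\K\subseteq\{L>0\}$ is compact. There is $c_0>0$, depending only on $\eta$ and $\K$, with the following property. If $f(t_0)\in C^1_c$ is supported in $\K_\eta$, then the solution of \eqref{eq:NL} exists, is as regular as its data and is supported in $\K_{2\eta}$ for as long as $\int_{t_0}^t\|\nabla\psi\|_{L^\infty}\ud t'\leq c_0$.
\end{lemma}

\begin{proof}
Along the characteristics of \eqref{eq:NL}, $\dot H=-v\cdot\nabla\psi$ and $\dot L=-2\bL\cdot(x\times\nabla\psi)$. For small $c_0$, the support therefore remains in $\K_{3\eta/2}$. We may then replace $\Phi$ by a smooth function near $x=0$. The local theory of the Vlasov--Poisson system \cite{Rein} is unaffected by a smooth external field with bounded derivatives. It gives a unique $C^1$ solution, which continues and retains any higher regularity while its support stays bounded.
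\end{proof}

\section{Proof of Theorem~\ref{thm:drift}: the drift of a shell}\label{sec:drift}

In this section $f_*$ is nondegenerate. We fix $\eta$ so that $\K_{3\eta}$ is a compact subset of $\mathcal U$ on which $\Theta<2\pi$, and work in the interior of $\K_{3\eta}$.

\subsection{Hamilton's vector and its primitives}

\begin{lemma}\label{lem:h}
Let $S=\frac rL(\bn\otimes\bn-\tau\otimes\tau)$. Then
\begin{equation}\label{eq:hid}
\T\bh=-\nabla\varphi_*,\qquad \nabla_v\bh=I-S,\qquad \int f_*S\ud v=0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\T\bL=0$ and $\T\hat x=\bL\times\hat x/r^2$, so $\T(\bL\times\hat x)=-L\hat x/r^2=-L\nabla\Phi$. Together with $\T v=-\nabla V$, this gives the first identity.

With $v_\perp=v-w\hat x$, we have $\bL\times\hat x/L=v_\perp/(r|v_\perp|^2)$. Its derivative in $v$ is $(\bn\otimes\bn+\tau\otimes\tau-2\tau\otimes\tau)/(r|v_\perp|^2)=S$.

Finally, rotating $v$ by $\pi/2$ about $\hat x$ preserves $f_*$ and changes $S$ to $-S$.
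\end{proof}

Call a vector-valued function $a$ \emph{planar} if $a\cdot\bL=0$ and $a(Ax,Av)=Aa(x,v)$ for $A\in SO(3)$. The function $\bh$ is planar and odd in $v$.

\begin{lemma}\label{lem:chi}
Set $\chi_0=\bh$. There are planar $C^1$ functions $\chi_1$ and $\chi_2$ such that $\T\chi_{j+1}=\chi_j$ for $j=0,1$. The function $\chi_1$ is even in $v$, and $\iint f_*\chi_j=0$ for $j=0,1,2$.
\end{lemma}

\begin{proof}
Since $0<\Theta<2\pi$, the map $\Rot(\Theta)-I$ is invertible on the plane $\bL^\perp$. For planar $a$, define
\begin{equation}\label{eq:chi}
\chi=(\Rot(\Theta)-I)^{-1}\int_0^Pa\circ Z_s\ud s .
\end{equation}
This function is planar. By \eqref{eq:return}, $a\circ Z_P=\Rot(\Theta)a$, and hence $\T\chi=a$. It is the only planar solution, because $\T\chi=0$ implies $\chi=\Rot(\Theta)\chi$. We apply this twice.

The reflection $v\mapsto-v$ preserves planarity and reverses the sign of $\T$. So $\chi_1$ is even by uniqueness. The vectors $\iint f_*\chi_j$ are invariant under rotations, so they vanish.
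\end{proof}

\subsection{Linear growth}

\begin{proof}[Proof of part (1) of Theorem~\ref{thm:drift}]
Define
\begin{equation}\label{eq:g01}
\psi_d=d\cdot\nabla\varphi_*,\qquad g_0=-\{d\cdot\bh,f_*\},\qquad g_1=\{d\cdot\chi_1,f_*\}.
\end{equation}
For a test function $\zeta(x)$, Lemma~\ref{lem:h} gives
\[
\langle\zeta,g_0\rangle=-\iint f_*\nabla\zeta\cdot(I-S)d\ud x\ud v=\int\zeta\, d\cdot\nabla\rho_*\ud x .
\]
The function $g_1$ is odd in $v$. Using also \eqref{eq:commute}, we obtain
\begin{equation}\label{eq:Jordan}
\T g_0=\{\psi_d,f_*\},\qquad \rho[g_0]=\Delta\psi_d,\qquad \T g_1=-g_0,\qquad \rho[g_1]=0 .
\end{equation}
Thus $g_1+tg_0$ solves \eqref{eq:lin} with potential $t\psi_d$.
\end{proof}

\subsection{Nonlinear amplification}

\begin{proof}[Proof of part (2) of Theorem~\ref{thm:drift}]
Let $\mathcal N$ be the interior of $\K_\eta$. Implicit constants depend only on $f_*$ and $\eta$. Since $\iint\bh f_*=0$, we have $p\ls\|f_\ini-f_*\|_{L^1}\leq cp^{1/2}$. So $p\leq1$ if $c$ is small. Put $s=p^{-1/4}$ and $D=cp^{3/4}$. Suppose, for contradiction, that $\|\nabla\psi(t)\|_{L^\infty}<D$ at all times $t\leq2s$ at which the solution exists.

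\pfstep{Step 1: A rough bound} Since $sD\leq c$, Lemma~\ref{lem:persist} shows that the solution exists on $[0,2s]$ and is supported in $\K_{2\eta}$. We have
\[
(\rd_t+\T-\nabla\psi\cdot\nabla_v)(f-f_*)=\nabla\psi\cdot\nabla_vf_*,
\]
and the flow of the operator on the left preserves volume. Hence
\[
E:=\sup_{t\leq2s}\|f(t)-f_*\|_{L^1}\ls cp^{1/2}+sD\ls cp^{1/2}.
\]

\pfstep{Step 2: Three moments} Let $p_j(t)=\iint f\chi_j$. Then $|p_j|\ls E$ and $|p_0(0)|=p$. By \eqref{eq:NL},
\[
\dot p_j=\iint f\,(\T\chi_j-\nabla\psi\cdot\nabla_v\chi_j).
\]
For $j=0$ we use \eqref{eq:hid} and the vanishing of the total self-force $\int\rho[f]\nabla\varphi\ud x$. This gives
\[
\dot p_0=-\int\rho[f]\nabla\varphi\ud x+\iint fS\nabla\psi=\iint(f-f_*)S\nabla\psi=O(ED).
\]
For $j=1$, the function $\nabla_v\chi_1$ is odd in $v$, so we may again replace $f$ by $f-f_*$ in the error term. For $j=2$ we only use that the mass is bounded. We obtain
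\[
\dot p_1=p_0+O(ED),\qquad \dot p_2=p_1+O(D).
\]

\pfstep{Step 3: Conclusion} Integrating these three relations and using $s\geq1$,
\[
p_2(2s)-2p_2(s)+p_2(0)=s^2p_0(0)+O(s^3ED+sD).
\]
The left side is $O(E)$. Therefore $p^{1/2}=s^2p\ls E+s^3ED+sD\ls cp^{1/2}$. This is false if $c$ is small enough.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:generic}: the dispersion operator}\label{sec:form}

From now on all shells are smooth. The operator $\T$ is skew-adjoint on $L^2(\supp f_*)$. For $\RE\lambda>0$, let
\[
R_\lambda a=(\lambda+\T)^{-1}a=\int_0^\infty e^{-\lambda s}a\circ Z_{-s}\ud s .
\]
On this space,
\begin{equation}\label{eq:RL2}
\|R_\lambda\|\leq\frac1{\RE\lambda},\qquad \|\T R_\lambda\|\leq1+\frac{|\lambda|}{\RE\lambda}.
\end{equation}

Let $X^k$ be the space of $\psi\in L^6(\R^3)$ with $\nabla\psi\in H^k$, normed by $\|\nabla\psi\|_{H^k}$. Define
\[
M_\lambda\psi=-\Delta^{-1}\rho[R_\lambda\{\psi,f_*\}],\qquad
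B_\lambda(\psi',\psi)=\int\nabla\psi'\cdot\nabla M_\lambda\psi\ud x=\langle\psi',R_\lambda\{\psi,f_*\}\rangle .
\]
For $\lambda>0$ and real $\psi\in X^0$, set
\[
Q_\lambda(\psi)=\|\nabla\psi\|_{L^2}^2+B_\lambda(\psi,\psi).
\]
Given a source $b$ supported in $\supp f_*$, the system
\begin{equation}\label{eq:resolvent}
(\lambda+\T)g=\{\psi,f_*\}+b,\qquad\Delta\psi=\rho[g]
\end{equation}
is equivalent to
\begin{equation}\label{eq:reduced}
(I+M_\lambda)\psi=\Delta^{-1}\rho[R_\lambda b],\qquad g=R_\lambda(\{\psi,f_*\}+b).
\end{equation}

\begin{lemma}\label{lem:sym}
The bilinear form $B_\lambda$ is symmetric. If $\supp f_*\subseteq\{|x|\leq R,\ |v|\leq R\}$, then
\begin{equation}\label{eq:Bbound}
|B_\lambda(\psi',\psi)|\ls_R\frac{\|\nabla_vf_*\|_{L^\infty}}{\RE\lambda}\,\|\psi'\|_{L^2(|x|\leq R)}\|\nabla\psi\|_{L^2}.
\end{equation}
In particular, $M_\lambda$ is compact on $X^0$, holomorphic in $\lambda$, and self-adjoint for real $\lambda$.
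\end{lemma}

\begin{proof}
The bound follows from \eqref{eq:RL2}, and compactness follows from Rellich's theorem. For smooth $\psi$ and $\psi'$,
\[
B_\lambda(\psi',\psi)=\int_0^\infty e^{-\lambda s}\langle f_*,\{\psi'\circ Z_s,\psi\}\rangle\ud s .
\]
Change variables first by $Z_{-s}$ and then by $v\mapsto-v$. The second map reverses both time and the bracket. Thus
\[
\langle f_*,\{\psi'\circ Z_s,\psi\}\rangle=\langle f_*,\{\psi',\psi\circ Z_{-s}\}\rangle=\langle f_*,\{\psi\circ Z_s,\psi'\}\rangle . \qedhere
\]
\end{proof}

\begin{definition}
The \textbf{inertia} of a nondegenerate shell is
\begin{equation}\label{eq:m}
\fm=-\frac13\iint\bh\cdot\{\chi_1,f_*\}\ud x\ud v .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:inertia}
Let $f_*$ be nondegenerate, let $|d|=1$, and let $\psi_d$ and $g_1$ be as in \eqref{eq:g01}. For $\lambda>0$,
\[
|Q_\lambda(\psi_d)-\fm\lambda^2|\leq2\lambda^3\|\chi_1\|_{L^2(\supp f_*)}\|g_1\|_{L^2}.
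\]
\end{proposition}

\begin{proof}
By \eqref{eq:Jordan} and $R_\lambda\T=I-\lambda R_\lambda$,
\[
R_\lambda\{\psi_d,f_*\}=g_0+\lambda g_1-\lambda^2R_\lambda g_1 .
\]
Also $\langle\psi_d,g_0\rangle=-\|\nabla\psi_d\|^2_{L^2}$ and $\langle\psi_d,g_1\rangle=0$. Hence $Q_\lambda(\psi_d)=-\lambda^2\langle\psi_d,R_\lambda g_1\rangle$. Now use $\psi_d=-\T(d\cdot\bh)$ and $d\cdot\bh=\T(d\cdot\chi_1)$, and integrate by parts twice:
\[
-\langle\psi_d,R_\lambda g_1\rangle=-\langle d\cdot\bh,\T R_\lambda g_1\rangle=-\langle d\cdot\bh,g_1\rangle-\lambda\langle d\cdot\chi_1,\T R_\lambda g_1\rangle .
\]
By rotation invariance, $-\langle d\cdot\bh,g_1\rangle=\fm$. The last term is bounded using \eqref{eq:RL2}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:generic}: nonlinear instability}\label{sec:nonlinear}

To treat a fixed shell and a family of small shells together, we work with sequences.

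\begin{definition}\label{def:adm}
A sequence of smooth shells $f_n$, with parameters $\ep_n\in(0,1]$, is \textbf{admissible} if the following conditions hold uniformly in $n$.
\begin{enumerate}
\item For some $\eta>0$, the sets $\K_{2\eta}$ associated with $f_n$ lie in a fixed compact set $\K\subseteq\{L>0\}$.
\item For all $k$, $\|f_n\|_{C^k}\ls_k\ep_n$.
\item On $\supp f_n$ we have $P\gtrsim1$. For every multi-index $\alpha$, we have $|\rd^\alpha P|\ls_\alpha1$ and $|\rd^\alpha(\Theta-2\pi)|\ls_\alpha\ep_n$ there.
\item For some $\nu_0>0$, the form $Q_{\nu_0\ep_n}$ associated with $f_n$ takes a negative value.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:abstract}
Every admissible sequence has a subsequence along which $f_n$ is exponentially unstable, with rate and amplitude in $[c\ep_n,c^{-1}\ep_n]$ for a fixed $c>0$.

Suppose in addition that the restriction of $M_{\nu\ep_n}$ to radial functions in $X^0$ tends to zero in norm, locally uniformly in $\RE\nu>0$. Then \eqref{eq:un3} remains true with $\varphi_*$ replaced by any radial function.
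\end{theorem}

In this section we often write $f_*=f_n$ and $\ep=\ep_n$. Implicit constants are independent of $n$.

\subsection{Resolvent estimates without loss}

\begin{lemma}\label{lem:res}
Let $\lambda=\nu\ep$, with $\nu$ in a compact subset of $\{\RE\nu>0\}$. For $b$ supported in $\supp f_*$ and all $k\geq0$,
\[
\|R_\lambda b\|_{H^k}\ls_k\ep^{-1}\|b\|_{H^k},\qquad \|M_\lambda\psi\|_{X^{k+1}}\ls_k\|\psi\|_{X^k}.
\]
\end{lemma}

\begin{proof}
Split the time integral into radial periods:
\[
R_\lambda b=\sum_{j\geq0}\int_0^1Pe^{-\lambda(j+s)P}\,b\circ\Psi_{j,s}\ud s,\qquad \Psi_{j,s}(z)=Z_{-(j+s)P(z)}(z).
\]
The map $\Psi_{j,s}$ preserves $\supp f_*$. It also preserves volume, because $\T P=0$ makes the vector field $P\T$ divergence free. By \eqref{eq:return},
\[
\Psi_{j,s}(z)=\Rot\big(-j(\Theta(z)-2\pi)\big)Z_{-sP(z)}(z).
\]
So on $\supp f_*$ its derivatives of order $i$ are $O((1+j\ep)^i)$. Those of $Pe^{-\lambda(j+s)P}$ are $O((1+j\ep)^ie^{-cj\ep})$. The first estimate follows from $\sum_j(1+j\ep)^ke^{-cj\ep}\ls_k\ep^{-1}$.

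The second follows from the first, the bound $\|\{\psi,f_*\}\|_{H^k}\ls\ep\|\psi\|_{X^k}$, and elliptic regularity for compactly supported densities.
\end{proof}

\subsection{The growing mode}

Write $A_n(\nu)=I+M_{\nu\ep_n}$, acting on $X^0$.

\begin{lemma}\label{lem:mode}
Along a subsequence, there are $\nu_*\geq\nu_0$ and complex numbers $\nu_n\to\nu_*$ such that $A_n(\nu_n)$ has a nontrivial kernel. Moreover, for each integer $m\geq2$, the inverses $A_n(\nu)^{-1}$ exist and are uniformly bounded for $n$ large and $\nu$ near $m\nu_*$.
\end{lemma}

\begin{proof}
\pfstep{Step 1: A limiting family} Choose real orthogonal projections $\Pi_m$ of finite rank on $X^0$ which converge strongly to $I$. The restriction map from $X^0$ to $L^2(|x|\leq R)$ is compact. By \eqref{eq:Bbound} and the symmetry of $B_\lambda$, it follows that
\[
\|M_{\nu\ep_n}-\Pi_mM_{\nu\ep_n}\Pi_m\|\to0\qquad\text{as }m\to\infty,
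\]
uniformly in $n$ and locally uniformly in $\nu$. Also $\|M_{\nu\ep_n}\|\ls1/\RE\nu$. By Montel's theorem and a diagonal argument, a subsequence of $A_n$ converges in norm, locally uniformly in $\RE\nu>0$. The limit $A$ is holomorphic, $A(\nu)-I$ is compact, and $\|A(\nu)-I\|\ls1/\RE\nu$.

\pfstep{Step 2: The largest real singular point} For real $\nu$, the operator $A(\nu)$ is self-adjoint. The bottom of its spectrum is continuous in $\nu$ and tends to $1$ as $\nu\to\infty$. By condition (4) of Definition~\ref{def:adm}, it is at most $0$ at $\nu_0$. So there is a largest real $\nu_*\geq\nu_0$ at which $A$ is not invertible. The invertibility of $A(m\nu_*)$ for $m\geq2$ gives the last assertion.

\pfstep{Step 3: Persistence} By the analytic Fredholm theorem, $A$ is invertible on the boundary of every small disc centered at $\nu_*$. So $A_n^{-1}$ is uniformly bounded there for large $n$. Suppose that $A_n$ were invertible throughout the disc for infinitely many $n$. The maximum principle would then bound $A_n(\nu_*)^{-1}$, and $A(\nu_*)$ would be invertible, a contradiction. This yields the points $\nu_n$, and the Fredholm alternative gives the kernel.
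\end{proof}

\subsection{Proof of Theorem~\ref{thm:abstract}}

\begin{proof}
Let $\lambda=\nu_n\ep$ and $\sigma=\RE\lambda$. For large $n$ we have $\frac12\nu_*\ep\leq\sigma\leq2\nu_*\ep$. Choose $\psi_{10}\in\ker A_n(\nu_n)$ with $\|\psi_{10}\|_{X^0}=1$. We fix an integer $N\geq1$ in Step 3 and then a small $\theta\in(0,1)$. Both are independent of $n$, and implicit constants may depend on $N$ but not on $\theta$.

Define $t_1$ and $t_0$ by $e^{\sigma t_1}=\theta$ and $e^{\sigma t_0}=\delta\theta$. Multiplying $\psi_{10}$ by $\sqrt{-1}$ if necessary, we arrange that
\begin{equation}\label{eq:phase}
\|\RE(e^{\lambda t_1}\psi_{10})\|_{X^0}\geq\theta/\sqrt2 .
\end{equation}

\pfstep{Step 1: An approximate solution} Put $g_{10}=R_\lambda\{\psi_{10},f_*\}$, and let $(g_{01},\psi_{01})$ be the complex conjugate of $(g_{10},\psi_{10})$. For $i,j\geq0$ write $\lambda_{ij}=i\lambda+j\bar\lambda$. For $2\leq i+j\leq N$, define $(g_{ij},\psi_{ij})$ inductively as the solution of \eqref{eq:resolvent} with parameter $\lambda_{ij}$ and source
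\[
b_{ij}=\ep\sum\nabla\psi_{i'j'}\cdot\nabla_vg_{i''j''}.
\]
The sum is over nonzero pairs with $(i',j')+(i'',j'')=(i,j)$.

Since $\lambda_{ij}/\ep\to(i+j)\nu_*$, Lemma~\ref{lem:mode} allows us to solve \eqref{eq:reduced} with a uniform bound in $X^0$. Lemma~\ref{lem:res} then raises the regularity one derivative at a time, and the same applies to $\psi_{10}$. The factor $\ep$ in the source cancels the factor $\ep^{-1}$ from the resolvent. Thus, for every $k$,
\[
\|g_{ij}\|_{H^k}+\|\psi_{ij}\|_{X^k}\ls_k1,\qquad \supp g_{ij}\subseteq\supp f_* .
\]
By uniqueness, $g_{ji}=\overline{g_{ij}}$. Hence
\[
f_\app=f_*+\ep\sum_{1\leq i+j\leq N}e^{\lambda_{ij}t}g_{ij},\qquad \psi_\app=\ep\sum_{1\leq i+j\leq N}e^{\lambda_{ij}t}\psi_{ij}
\]
are real. They satisfy $\Delta\psi_\app=\rho[f_\app-f_*]$ and, for $t\leq0$,
\begin{equation}\label{eq:app}
(\rd_t+\T-\nabla\psi_\app\cdot\nabla_v)f_\app=\mathcal E,\qquad \|\mathcal E(t)\|_{L^2\cap L^\infty}\ls\ep^2e^{(N+1)\sigma t}.
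\end{equation}

\pfstep{Step 2: Nonnegative data} Follow a characteristic of \eqref{eq:app} backwards in time. Either it leaves $\supp f_*$, where $f_\app$ vanishes, or it stays in $\supp f_*$ for all earlier times. In the second case we use that $f_\app\to f_*\geq0$ uniformly as $t\to-\infty$. In both cases, integrating $\mathcal E$ gives $f_\app(t)\geq-C_1\ep e^{(N+1)\sigma t}$.

Choose a smooth $0\leq\zeta\leq1$ supported in $\K_\eta$ and equal to $1$ on $\supp f_*$. Let $f$ solve \eqref{eq:NL} with
\[
f(t_0)=f_\app(t_0)+C_1\ep e^{(N+1)\sigma t_0}\zeta\geq0 .
\]
These data satisfy \eqref{eq:un1}.

\pfstep{Step 3: The error} Let $g=f-f_\app$ and $\psi_g=\Delta^{-1}\rho[g]$, so that $\psi=\psi_\app+\psi_g$. Then
\[
(\rd_t+\T-\nabla\psi\cdot\nabla_v)g=\nabla\psi_g\cdot\nabla_vf_\app-\mathcal E .
\]
If $\theta$ is small depending on $N$, then $\|\nabla_vf_\app\|_{L^\infty}\leq\|\nabla_vf_*\|_{L^\infty}+\ep$ for $t\leq t_1$. While $f$ is supported in $\K$, we also have $\|\nabla\psi_g\|_{L^2}\leq C_\K\|g\|_{L^2}$. Hence
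\[
\frac{\mathrm d}{\mathrm dt}\|g\|_{L^2}\leq C_0\ep\|g\|_{L^2}+\|\mathcal E\|_{L^2},
\]
where $C_0\geq1$ is independent of $N$. Fix $N$ with $(N+1)\nu_*\geq4C_0$, so that $(N+1)\sigma\geq2C_0\ep$. Gr\"onwall's inequality gives
\begin{equation}\label{eq:error}
\|g(t)\|_{L^2}\ls\ep e^{(N+1)\sigma t}.
\end{equation}

Since $f$ is transported, $\|g\|_{L^\infty}\ls\ep$. By interpolation,
\[
\|\nabla\psi_g\|_{L^\infty}\ls\|g\|_{L^4}\ls\ep e^{(N+1)\sigma t/2}\leq\ep e^{\sigma t}.
\]
Therefore $\int_{t_0}^t\|\nabla\psi\|_{L^\infty}\ud t'\ls\theta$. For small $\theta$, Lemma~\ref{lem:persist} and a continuity argument show that $f$ is smooth and supported in $\K_{2\eta}$ on all of $[t_0,t_1]$.

\pfstep{Step 4: Growth of the field} By \eqref{eq:error},
\begin{equation}\label{eq:expansion}
\|\psi(t)-2\ep\RE(e^{\lambda t}\psi_{10})\|_{X^0}\ls\ep e^{2\sigma t}\qquad\text{on }[t_0,t_1].
\end{equation}
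Take $a=\ep\theta$ and shift $t_0$ to $0$. For small $\theta$, \eqref{eq:expansion} and \eqref{eq:phase} give \eqref{eq:un2} and \eqref{eq:un3}.

For the last assertion, let $\Pi$ be the spherical average. It is an orthogonal projection on $X^0$, and it commutes with $M_\lambda$. So $\Pi\psi_{10}$ is a radial element of $\ker A_n(\nu_n)$, and it vanishes for large $n$ by the additional hypothesis. Applying $I-\Pi$ in \eqref{eq:expansion} yields $\|(I-\Pi)\varphi(t_1)\|_{X^0}\geq a$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: small shells with negative inertia}\label{sec:small}

Let $F\geq0$ be nonzero, smooth and compactly supported in $\{L>0,\ -\frac1{2L}<H<0\}$. For $(H,L)$ in this set, the Kepler orbit has eccentricity, period and radial speed given by
\[
\fe^2=1+2HL,\qquad P_0=2\pi(-2H)^{-3/2},\qquad w_0(r;H,L)=\Big(2H+\frac2r-\frac L{r^2}\Big)^{1/2}.
\]
In integrals containing $w_0$, the domain is always restricted to the set where the radicand is positive. Define
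\begin{equation}\label{eq:rhoG}
\rho_0(r)=\frac{2\pi}{r^2}\iint\frac{F}{w_0}\ud H\ud L,\qquad G(H,L)=\int r^2\rho_0(r)\,w_0(r;H,L)\ud r .
\end{equation}
Since $\mathrm dv=\pi r^{-2}\ud w\ud L$ on spherically symmetric functions, $\rho_0$ is the density of $F(\frac12|v|^2+\Phi,L)$. The function $G$ is $C^1$, and it is positive on $\supp F$.

\subsection{Construction of the shells}

\begin{lemma}\label{lem:exist}
For small $\ep$ there is a smooth nondegenerate shell $f_*=\ep F(H,L)$, and $\rho_*/\ep\to\rho_0$ uniformly as $\ep\to0$. Conditions (1)--(3) of Definition~\ref{def:adm} hold uniformly in $\ep$.
\end{lemma}

\begin{proof}
For small $|s|$, the function $\Gamma(r,s)=\int F(\frac12|v|^2+\Phi+s,L)\ud v$ is smooth and is supported in a fixed compact range of $r>0$. For small $\ep$, the map $\varphi\mapsto\ep\Delta^{-1}\Gamma(r,\varphi)$ is a contraction on a small ball of bounded continuous radial functions. Its fixed point $\varphi_*$ satisfies $\|\varphi_*\|_{C^k}\ls_k\ep$, by repeated use of the equation. The support of $f_*$ contains no circular orbit. This gives the convergence of the densities and conditions (1) and (2).

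For (3), consider the potentials $\Phi+s\varphi_*/\ep$ with $0\leq s\leq\ep$. By \eqref{eq:PTheta}, the corresponding $P$ and $\Theta$ are smooth in $(s,x,v)$ near $\supp f_*$, with uniform bounds. At $s=0$ they equal $P_0$ and $2\pi$.
\end{proof}

\subsection{The limit of the inertia}

\begin{proposition}\label{prop:limit}
As $\ep\to0$, the inertia of these shells tends to
\begin{equation}\label{eq:m0}
\fm_0(F)=\frac{4\pi^2}3\iint\rd_LF\,\frac{P_0^2\fe^4}{LG}\ud H\ud L .
\end{equation}
If $\fm_0(F)<0$, then condition (4) of Definition~\ref{def:adm} holds for all small $\ep$, with a fixed $\nu_0$.
\end{proposition}

\begin{proof}
All limits below are uniform on $\supp f_*$.

\pfstep{Step 1: The precession angle} Multiply \eqref{eq:Sturm} by $\sin\vartheta$ and integrate from $0$ to $\Theta/2$:
\[
y'(\Theta/2)\sin(\Theta/2)=-\int_0^{\Theta/2}\frac{r^4\rho_*}L\,y\sin\vartheta\ud\vartheta .
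\]
As $\ep\to0$, we have $\Theta\to2\pi$ and $y\to-\frac{\fe}L\sin\vartheta$ in $C^1$. On the outgoing half of the Kepler orbit, $w_0=\frac\fe\ell\sin\vartheta$ and $\mathrm d\vartheta=\ell\ud r/(r^2w_0)$. Hence
\begin{equation}\label{eq:prec}
\frac{2\pi-\Theta}\ep\longrightarrow\frac2L\int_0^\pi r^4\rho_0\sin^2\vartheta\ud\vartheta=\frac{2\ell G}{\fe^2}.
\end{equation}

\pfstep{Step 2: The inertia} By \eqref{eq:hid}, $\int_0^P\bh\circ Z_s\ud s=P\bh+O(\ep)$. On $\bL^\perp$ we have $\Rot(\Theta)-I=-(2\pi-\Theta)\,\bn\times{}+O(\ep^2)$, and the inverse of $\bn\times{}$ is $-\bn\times{}$. So \eqref{eq:chi} and \eqref{eq:prec} give
\begin{equation}\label{eq:chilimit}
\ep\chi_1=\frac{P_0\fe^2}{2\ell G}\,\bn\times\bh+o(1).
\end{equation}
The Hamiltonian flow of $L$ is the rotation with angular velocity $2\bL$. Since $\chi_1$ is planar, $\{\chi_1,L\}=2\bL\times\chi_1$. Thus
\begin{equation}\label{eq:g1limit}
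\{\chi_1,f_*\}=\ep\,\rd_HF\,\bh+2\ep\,\rd_LF\,\bL\times\chi_1=-\rd_LF\,\frac{P_0\fe^2}G\,\bh+o(1).
\end{equation}
Moreover $|\bh|^2=w^2+(\frac\ell r-\frac1\ell)^2=\fe^2/L+O(\ep)$. On functions of $(H,L)$, we have $\mathrm dx\ud v=4\pi^2P\ud H\ud L$. Substituting in \eqref{eq:m} yields \eqref{eq:m0}.

\pfstep{Step 3: A negative direction} By \eqref{eq:chilimit} and \eqref{eq:g1limit}, $|\chi_1|\ls\ep^{-1}$ and $|g_1|\ls1$. Proposition~\ref{prop:inertia} gives
\[
Q_{\nu\ep}(\psi_d)\leq\nu^2\ep^2\big(\fm_0(F)+o(1)+C\nu\big).
\]
If $\fm_0(F)<0$, this is negative for a fixed small $\nu$ and all small $\ep$.
\end{proof}

\subsection{Concentrated profiles}

\begin{proposition}\label{prop:negative}
Let $L_0>0$ and $-\frac1{2L_0}<H_0<0$. There is a neighborhood $\mathcal O$ of $(H_0,L_0)$ such that $\fm_0(F)<0$ for every nonzero $0\leq F\in C^\infty_c(\mathcal O)$.
\end{proposition}

\begin{proof}
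The quantity $\fm_0$ is unchanged when $F$ is multiplied by a positive constant. So it suffices to show that $\fm_0(F)\to-\infty$ along any sequence with $\iint F\ud H\ud L=1$ whose supports shrink to $(H_0,L_0)$. Let $r_-<r_+$ be the turning points of that orbit.

By \eqref{eq:rhoG},
\begin{equation}\label{eq:rholimit}
r^2\rho_0(r)\longrightarrow\frac{2\pi}{w_0(r;H_0,L_0)}\qquad\text{locally uniformly on }(r_-,r_+),
\end{equation}
while $\int r^2\rho_0\ud r=\pi\iint FP_0\ud H\ud L$ stays bounded. Hence $1\ls G\ls1$ on $\supp F$, uniformly along the sequence. Also $\rd_LG=-\frac12\int\rho_0/w_0\ud r$. Integrating \eqref{eq:m0} by parts in $L$,
\[
\fm_0(F)=-\frac{4\pi^2}3\iint F\Big[\frac1G\,\rd_L\Big(\frac{P_0^2\fe^4}L\Big)+\frac{P_0^2\fe^4}{2LG^2}\int\frac{\rho_0}{w_0}\ud r\Big]\ud H\ud L .
\]
The first term in the bracket is bounded. The coefficient of the second is bounded below by a positive constant. By Fubini's theorem and \eqref{eq:rhoG},
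\[
\fm_0(F)\leq C-c\iint F\int\frac{\rho_0}{w_0}\ud r\ud H\ud L=C-\frac c{2\pi}\int r^2\rho_0^2\ud r .
\]
The function $w_0^2(\,\cdot\,;H_0,L_0)$ has simple zeros at $r_\pm$. By \eqref{eq:rholimit} and Fatou's lemma, the last integral tends to infinity.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:generic}: putting everything together}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\mathcal O$ from Proposition~\ref{prop:negative}. Part (1) is Lemma~\ref{lem:exist}. By Proposition~\ref{prop:limit}, any sequence of these shells with $\ep_n\to0$ is admissible after finitely many terms are discarded.

If $\psi$ is radial, then $\{\psi,L\}=0$, and so $\{\psi,f_*\}=\T(\ep\,\rd_HF\,\psi)$. By \eqref{eq:RL2}, $\|M_{\nu\ep}\psi\|_{X^0}\ls\ep\|\psi\|_{X^0}$, locally uniformly in $\RE\nu>0$. Thus the additional hypothesis of Theorem~\ref{thm:abstract} holds.

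If no pair $(\ep_0,c)$ worked, there would be $\ep_n\to0$ such that parts (2) and (3) do not both hold for $\ep=\ep_n$ and $c=1/n$. This contradicts Theorem~\ref{thm:abstract}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $\mathcal G$ be the set of smooth shells for which $Q_\lambda$ takes a negative value for some $\lambda>0$. For $f_*\in\mathcal G$, the constant sequence $f_n=f_*$ with $\ep_n=1$ is admissible by Lemma~\ref{lem:period}. So $f_*$ is exponentially unstable by Theorem~\ref{thm:abstract}.

\pfstep{Step 1: Openness} If $Q_\lambda(\psi)<0$, we may take $\psi\in C^\infty_c$ by density. We have
\[
B_\lambda(\psi,\psi)=\int_0^\infty e^{-\lambda s}\langle\psi\circ Z_s,\nabla\psi\cdot\nabla_vf_*\rangle\ud s .
\]
When shells converge, their potentials converge in $C^2$, and their flows converge on the supports for bounded times. By dominated convergence, $Q_\lambda(\psi)$ converges as well.

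\pfstep{Step 2: Density} Let $f_*$ be a smooth shell supported in $\{r<R\}$. Its total potential equals $-\mu/r$ for $r\geq R$, with some $\mu>1$. Let $f_\ep$ be the shells of Theorem~\ref{thm:main} for a profile $F$ whose orbits lie in $\{r>2R\}$, and let $\varphi_\ep$ be their potentials. Set
\[
\tilde f_\ep(x,v)=\mu^{-1/2}f_\ep(x,\mu^{-1/2}v).
\]
This is a steady state for the external potential $-\mu/r$. Its own potential $\mu\varphi_\ep$ is constant for $r\leq R$. Hence $f_*+\tilde f_\ep$ is a smooth shell, and it converges to $f_*$ as $\ep\to0$.

The test function $\psi=d\cdot\nabla\varphi_\ep$ vanishes for $r\leq R$, so $\{\psi,f_*\}=0$. By scaling, the form $Q_{\sqrt\mu\lambda}(\psi)$ of $f_*+\tilde f_\ep$ therefore equals the form $Q_\lambda(\psi)$ of $f_\ep$. For $\lambda=\nu_0\ep$, this is negative by Step 3 of the proof of Proposition~\ref{prop:limit}.
\end{proof}

In particular, by Proposition~\ref{prop:inertia}, every smooth nondegenerate shell with $\fm<0$ belongs to $\mathcal G$, whatever its mass.

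\begin{proof}[Proof of Corollary~\ref{cor}]
Choose an exponentially unstable shell within $\gamma/2$ of $f_*$ in $C^k$. If $f_*$ is a shell, use Theorem~\ref{thm:generic}. If $f_*=0$, use Theorem~\ref{thm:main}, with $\ep$ a small multiple of $\min\{\gamma,1\}$. Let $t_2=T_\delta$ and $t_1=T_\delta-\sigma^{-1}\log6$. For small $\delta$, we have $t_1>T$, and $f^\delta(0)$ is within $\gamma$ of $f_*$ in $C^k$. By \eqref{eq:un2} and \eqref{eq:un3}, the fields at the times $t_1$ and $t_2$ differ by at least $a/2$ in $L^2$.
\end{proof}

\end{document}
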